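# Arakelov and Milnor–Wood rigidity in every dimension and rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Arakelov equality alone characterizes totally geodesic families of abelian varieties, over a quasi-projective base of any dimension. No condition on the length of the Higgs field, on stability, or on the compactification is needed. The same result holds for variations of Hodge structure of any weight. We also prove the Milnor–Wood inequality on varieties of log general type for all Hermitian Lie groups, and study its equality case. As a consequence, maximal representations of all lattices in SU(n,1), n ≥ 2, uniform or not, are standard.

## 1. Introduction

Let $Y$ be a smooth complex projective variety of dimension $n$, let $D$ be a simple normal crossing (snc) divisor, and put $U=Y\setminus D$ and $L=K_Y+D$. We assume only that $L$ is big, and write $v=\operatorname{vol}(L)$.

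By [BFJ], the volume is $C^1$ on the big cone. Its derivative at $L$ is $n\langle L^{n-1}\rangle$, where $\langle L^{n-1}\rangle$ is a curve class that equals $L^{n-1}$ if $L$ is nef. For $\xi\in H^2(Y,\mathbb R)$ put
$$\deg\xi=\xi\cdot\langle L^{n-1}\rangle .$$
Then $\Omega^1_Y(\log D)$ has slope $v/n$. If $(Y,D)$ has a minimal model, this is the degree computed on that model.

### 1.1. The Arakelov equality

**Previous results.** Viehweg and Zuo [VZ] proved the inequality
$$\mu(E^{1,0})-\mu(E^{0,1})\le\mu(\Omega^1_Y(\log D))\tag{1.1}$$
for irreducible variations of weight one, assuming that $\Omega^1_Y(\log D)$ is nef and $L$ is ample on $U$. Under these assumptions Möller, Viehweg and Zuo [MVZ] characterized Kuga fibre spaces by two conditions: equality in (1.1), and a second equality for the length of the iterated Higgs field. They left open whether the second condition is needed.

Costantini, Greb and Tamborini [CGT] pointed out gaps in the non-compact case. They removed the positivity assumptions for ball quotients when $U$ is projective or a surface. They still assume the length equality, and also the stability of all symmetric powers of the logarithmic cotangent sheaf.

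**New results.** Let $\mathbb V$ be a polarized complex variation of Hodge structure (VHS) on $U$ with unipotent local monodromy. Let $E=\bigoplus E^p$ be the canonical extension of its Higgs bundle, and put
$$\bar p=\frac{\sum p\operatorname{rk}E^p}{\operatorname{rk}E},\qquad \kappa(\mathbb V)=\sum_p(p-\bar p)^2\operatorname{rk}E^p .$$

A *Hermitian subdomain* of a period domain is an orbit $X=G_0\cdot o$ of a connected semisimple subgroup whose complexified Lie algebra is, at $o$, a Hodge substructure of type $\{(-1,1),(0,0),(1,-1)\}$. It is a closed horizontal submanifold and a Hermitian symmetric domain. In Siegel space these are the complete totally geodesic complex submanifolds.

**Theorem A.** *One has*
$$\sum_p p\deg E^p\le\kappa(\mathbb V)\,\frac vn.\tag{1.2}$$
*If equality holds, the image of the lifted period map lies in a Hermitian subdomain and has non-empty interior there.*

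In weight one, (1.2) is (1.1). For an irreducible unitary variation both sides of (1.2) vanish.

**Theorem B.** *Let $\mathbb W$ be a polarized $\mathbb Z$-VHS on $U$ with neat monodromy group $\Gamma$, whose period map is immersive at some point. The following are equivalent.*

*(a) Every irreducible complex summand of $\mathbb W$ satisfies equality in (1.2).*

*(b) There is a $\Gamma$-invariant Hermitian subdomain $X$ such that the period map factors through a map $\psi:U\to S=\Gamma\backslash X$ that is an isomorphism over the complement of an analytic subset of codimension at least two.*

*In this case $S$ is an arithmetic locally symmetric variety.*

Here $L$ is automatically big [Z]. Neatness holds after a finite étale cover, for example for abelian schemes with a level structure of level at least 3. So the length condition of [MVZ] and [CGT] is superfluous. Condition (b) cannot be weakened to a condition on the period image, since a cover of $S$ branched along a divisor has the same image.

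### 1.2. The Milnor–Wood inequality

Let $G$ be a connected adjoint simple Lie group of Hermitian type and real rank $r$, and let $\mathcal X=G/K$. Normalize the invariant Kähler form $\omega_{\mathcal X}$ to be $-i\partial\bar\partial\log(1-|z|^2)$ on each factor of a maximal polydisc. The semisimple case reduces to the simple one, since the Toledo invariant and the rank are both additive.

A *maximal ball* is a totally geodesic complex ball $\mathbb B^n\subset\mathcal X$ whose holomorphic sectional curvature is the largest value taken on $\mathcal X$. On it $\omega_{\mathcal X}=\frac r{n+1}\omega_{\mathbb B}$, where $\operatorname{Ric}\omega_{\mathbb B}=-\omega_{\mathbb B}$. The main example comes from the diagonal map $SU(n,1)\to SU(p,q)$, with $p\ge nq$.

**Previous results.** For projective varieties of general type, the inequality below and its equality case were known for classical groups of rank at most two, other than $SO^*(10)$. This is due to Koziarz–Maubon [KM2], and to Costantini–Greb [CG] for klt varieties. Spinaci [S] treated representations of Kähler groups that deform to holomorphic ones.

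For lattices in $SU(n,1)$ the inequality is due to Burger–Iozzi [BI1]. Maximal representations of *uniform* lattices were classified by Koziarz–Maubon [KM3] and Chaput–Maubon [CM]. For non-uniform lattices, rigidity was known for rank one targets [BI2, KM1], and for $SU(p,q)$ under a hypothesis excluding tube type factors in the Zariski closure (Pozzetti [P]).

**New results.** Let $\rho:\pi_1(U)\to G$ be a representation. Call a $\rho$-equivariant pluriharmonic map $f:\tilde U\to\mathcal X$ *tame* if $\partial f$ is bounded on local sections of $T_Y(-\log D)$ and $f^*\omega_{\mathcal X}$ is bounded for a metric of Poincaré type.

Every reductive $\rho$ has such a map, with values in the symmetric space of its Zariski closure. This is due to Corlette [C] if $D=\emptyset$ and to Mochizuki in general; see [Mo1, Appendix] for existence and [Mo2] for the two estimates. Put
$$\tau(f)=\tfrac1{2\pi}\deg[f^*\omega_{\mathcal X}].$$

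**Theorem C.** *Every tame equivariant pluriharmonic map satisfies*
$$|\tau(f)|\le r\,\frac{v}{n+1}.$$
*If $n\ge2$ and equality holds, then $f$ is a holomorphic or antiholomorphic map of generic rank $n$ into a maximal ball $\mathbb B^n$.*

If $D=\emptyset$, any smooth equivariant map gives the same number $\tau(\rho)$. This is the Toledo invariant of [KM2].

**Corollary D.** *Let $Y$ be a smooth projective variety of general type of dimension $n\ge2$, with canonical model $Y_c$. Every $\rho:\pi_1(Y)\to G$ satisfies $|\tau(\rho)|\le rK_{Y_c}^n/(n+1)$. Equality holds if and only if $Y_c$ is a smooth ball quotient whose universal cover is $\rho$-equivariantly biholomorphic or anti-biholomorphic to a maximal ball.*

**Corollary E.** *Let $\Gamma\subset SU(n,1)$, $n\ge2$, be any lattice, and let $\rho:\Gamma\to G$ be maximal in the sense of Burger–Iozzi. Then $\rho=\iota|_\Gamma\cdot c$, where:*

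- *$\iota:SU(n,1)\to G$ is a homomorphism inducing a holomorphic or antiholomorphic isomorphism of $\mathbb B^n$ onto a maximal ball;*
- *$c$ is a homomorphism from $\Gamma$ to a compact subgroup centralizing the image of $\iota$.*

### 1.3. Method and conventions

The Bochner formula we use is the one behind the Schwarz lemmas of Yau and Royden [R]. On compact manifolds with a given Kähler–Einstein metric or Ricci bound, arguments of this kind appear in Eyssidieux [E] and Spinaci [S].

There are two new ingredients.

1. Section 2 constructs a substitute for the Kähler–Einstein metric on any pair of log general type. It is precise enough to detect equality. The regularization is in the spirit of Guenancia [Gu].
2. Section 4 handles non-holomorphic maps. The equation $\theta\wedge\theta=0$ forces the optimal destabilizing subgroup of the holomorphic part of $\theta$ to control the other part as well (Lemma 4.3).

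Curvature forms represent $2\pi c_1$. We write $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$, where $(\operatorname{tr}_\omega\xi)\,\omega^n=n\,\xi\wedge\omega^{n-1}$.

A closed form that is bounded for a metric of Poincaré type extends by zero to a closed current on $Y$, and so has a class $[\xi]$. Such boundedness is preserved by pull-back to modifications [Mu, §1]. On complete manifolds we use Stokes' theorem for integrable forms with integrable differential.

We use three standard facts about a VHS [Gr, CKS, Ko].

- Its Higgs field is Poincaré bounded.
- If the local monodromy is unipotent, products of Chern forms of the Hodge metrics represent the corresponding classes of the canonical extensions.
- In that case the top Hodge bundle is nef.

## 2. Almost Kähler–Einstein metrics

Suppose that a big class $L'$ equals $P+N$, with $P$ nef, $N$ effective and $\operatorname{vol}P=\operatorname{vol}L'$. Then
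$$\langle L'^{\,n-1}\rangle=P^{n-1},\qquad P^{n-1}\cdot N=0.\tag{2.1}$$
Indeed, $\operatorname{vol}(L'+t\xi)\ge\operatorname{vol}(P+t\xi)$ with equality at $t=0$, and $\operatorname{vol}(P+tN)$ is constant on $[0,1]$. Differentiating gives (2.1).

**Proposition 2.1.** *Fix finitely many closed, real, Poincaré bounded 2-forms $\xi$ on $U$. There are modifications $\pi_j:Y_j\to Y$ with $\pi_j^{-1}(D)$ snc, Kähler forms $\omega_j$ of Poincaré type on $U_j=\pi_j^{-1}(U)$, and bounded functions $e_j\ge0$, with the following properties.*

*(a) $\operatorname{Ric}\omega_j\ge-(1+e_j)\omega_j$, and $\int e_j\omega_j^n\to0$.*

*(b) $\int\omega_j^n\to(2\pi)^nv$, and $\int\xi\wedge\omega_j^{n-1}\to(2\pi)^{n-1}\deg[\xi]$.*

*(c) In a chart of $U$, let $e^{\varphi_j}$ be the density of $\omega_j^n$. Then $\varphi_j\to\varphi$ and $\partial\varphi_j\to\partial\varphi$ almost everywhere, where $\varphi$ is plurisubharmonic. The densities $e^\varphi$ define a measure $\nu$ on $U$ of mass $(2\pi)^nv$.*

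*(d) $\limsup\int\omega_j\wedge\Theta\le\int i\partial\bar\partial\varphi\wedge\Theta$ for every compactly supported positive $(n-1,n-1)$-form $\Theta$ on $U$.*

*Proof.* **Step 1: the classes.** Fix an ample divisor $H$ and a Kähler form $\omega_H\in2\pi c_1(H)$. Let $\varepsilon=1/j$.

The class $L_\varepsilon=L+\varepsilon H$ is the log canonical class of a klt pair, because $aD+\varepsilon H$ is ample for small $a>0$. So its section ring is finitely generated [BCHM]. Hence there is a smooth modification $\pi:Y'\to Y$, with $D'=\pi^{-1}(D)$ snc, on which
$$\pi^*L_\varepsilon\sim_{\mathbb Q}P+N,$$
with $P$ semiample, $N$ effective and $P^n=\operatorname{vol}L_\varepsilon$. Write $K_{Y'}+D'=\pi^*L+J$. The divisor $J$ is effective and exceptional, and over $U$ it is the Jacobian divisor of $\pi$.

Adding effective exceptional divisors to a pulled-back class does not change its volume. So (2.1) shows that $P^{n-1}$ annihilates $N$ and every exceptional divisor, and that $\pi_*P^{n-1}=\langle L_\varepsilon^{n-1}\rangle$. The class $[\pi^*\xi]-\pi^*[\xi]$ lies in $\ker\pi_*$, so it is a combination of exceptional divisors. Therefore
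$$[\pi^*\xi]\cdot P^{n-1}=[\xi]\cdot\langle L_\varepsilon^{n-1}\rangle .$$

By Kodaira's lemma there is an effective $F'$ such that $A=P-tF'$ is ample for small rational $t>0$. Put $F=N+J+tF'$, so that
$$K_{Y'}+D'+\varepsilon\pi^*H\sim_{\mathbb Q}A+F .$$
Fix $t$ so small that $A^{n-1}\cdot F$, $|A^n-P^n|$ and $|[\pi^*\xi]\cdot(A^{n-1}-P^{n-1})|$ are less than $\varepsilon$.

**Step 2: the metrics.** Take a Kähler form $\omega_A\in2\pi c_1(A)$. Let $s_k$ define the components of $D'$, with small norms, and put
$$w=\sum_k\log\big((\log|s_k|^2)^2\big)\ge0 .$$
Then $\omega_0=\omega_A-i\partial\bar\partial w$ is a Kähler form of Poincaré type, and $dw$ and $i\partial\bar\partial w$ are bounded for it.

Let $s_F$ define an integral multiple $lF$, with $|s_F|^2\le\frac12$ for a metric of curvature $l\Theta_F$. For a suitable smooth volume form $\Omega$ on $Y'$, the form $\Omega_0=e^{-w}\Omega/\prod|s_k|^2$ satisfies
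$$i\partial\bar\partial\log\Omega_0=\omega_0+\Theta_F-\varepsilon\pi^*\omega_H .$$
For $0\le\delta\le\frac12$ put $f_\delta=\frac1l\log(|s_F|^2+\delta)$. For $\delta>0$ put $\chi_\delta=\delta/(|s_F|^2+\delta)$. Direct computation gives
$$\Theta_F+i\partial\bar\partial f_\delta\ge\chi_\delta\Theta_F\ge-C\chi_\delta\omega_0.\tag{2.2}$$
In Steps 2 and 3, constants may depend on $j$ but not on $\delta$.

For $\delta>0$, the function $f_\delta+\log(\Omega_0/\omega_0^n)$ is bounded, with all its derivatives, in quasi-coordinates. By the theorem of Cheng–Yau, Kobayashi and Tian–Yau [Kb, TY], there is a function $u$ with bounds of the same kind such that $\omega=\omega_0+i\partial\bar\partial u$ is equivalent to $\omega_0$ and
$$\omega^n=e^{u+f_\delta}\Omega_0 .$$
By (2.2), the form $\eta=\Theta_F+i\partial\bar\partial f_\delta+C\chi_\delta\omega_0$ is semipositive. We have $\operatorname{Ric}\omega\ge-\omega-\eta$, and Stokes' theorem gives
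$$\int\eta\wedge\omega^{n-1}=(2\pi)^nF\cdot A^{n-1}+C\int\chi_\delta\,\omega_0\wedge\omega^{n-1}.\tag{2.3}$$

**Step 3: no concentration along $F$.** We claim that
$$\lim_{\delta\to0}\int\chi_\delta\,\omega^k\wedge\omega_0^{n-k}=0\qquad(0\le k\le n).\tag{2.4}$$

Since $f_\delta\le0$, the Omori–Yau minimum principle gives $u\ge-C$. The function $u-w$ is $\omega_A$-plurisubharmonic on $Y'$. Its mean over a fixed ball away from $F\cup D'$ is bounded above, by Jensen's inequality and $\int\omega^n=(2\pi)^nA^n$. Hence $u-w\le C$ everywhere.

Put $W=1+w-f_\delta$ and $I_k=\int W\omega^k\wedge\omega_0^{n-k}$. Then $0\le u+C\le C'W$ and $i\partial\bar\partial W\le C\omega_0$. Integrating by parts,
$$I_k-I_{k-1}=\int(u+C)\,i\partial\bar\partial W\wedge\omega^{k-1}\wedge\omega_0^{n-k}\le C''I_{k-1}.$$
By dominated convergence $I_0=o(|\log\delta|)$, so the same holds for each $I_k$.

Separating the cases $|s_F|^2\ge\sqrt\delta$ and $|s_F|^2<\sqrt\delta$ gives $\chi_\delta\le\sqrt\delta+CW/|\log\delta|$ for small $\delta$. This proves (2.4).

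Now choose $\delta$ so small that:

- the last term of (2.3) and $\int\chi_\delta\omega^n$ are less than $\varepsilon$;
- $f_\delta-f_0$ and its $\omega_H$-gradient are less than $\varepsilon$ outside a subset of $Y$ of $\omega_H$-measure $2^{-j}$.

Set $\omega_j=\omega$ and $e_j=\operatorname{tr}_\omega\eta$. Then (a) holds. Property (b) follows from Stokes' theorem, Step 1, and the continuity of the volume and its derivative.

**Step 4: compactness.** Put $\nu_j=e^{u+f_0}\Omega_0$. Then $(1-\chi_\delta)\omega_j^n\le\nu_j\le\omega_j^n$, so $\int\nu_j\to(2\pi)^nv$.

In a chart of $U$, let $e^{\varphi_j^0}$ be the density of $\nu_j$. The function $\varphi_j^0\circ\pi$ is smooth apart from logarithmic poles along $N+tF'$, and
$$i\partial\bar\partial(\varphi_j^0\circ\pi)+\varepsilon\pi^*\omega_H=\omega_j+2\pi[N+tF'].\tag{2.5}$$
So $\varphi_j^0$ is $\varepsilon\omega_H$-plurisubharmonic, and $i\partial\bar\partial\varphi_j^0+\varepsilon\omega_H\ge\omega_j$.

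Take a chart of $Y$ in which $U$ is a product of discs and punctured discs. Let $Q$ be a relatively compact product of discs and annuli in it, with its complete metric $\omega_Q=-\operatorname{Ric}\omega_Q$. The function $\nu_j/\pi^*\omega_Q^n$ is continuous on $\pi^{-1}(Q)$ and tends to zero at the boundary. At a maximum, (2.5) gives
$$\omega_j\le\pi^*(\omega_Q+\varepsilon\omega_H)\le C\pi^*\omega_Q,$$
with $C$ independent of $j$ and $Q$. Since $\nu_j\le\omega_j^n$, the maximum is at most $C^n$. Letting $Q$ exhaust the chart, we see that all the $\nu_j$ are dominated by one integrable volume form on $U$.

Thus the $\varphi_j^0$ are locally uniformly bounded above. They do not tend to $-\infty$, because $v>0$. By compactness of plurisubharmonic functions, a subsequence converges, together with its gradient, in $L^1_{\rm loc}$ and almost everywhere.

Dominated convergence gives the mass of the limit $\nu$. Since $\varphi_j-\varphi_j^0=f_\delta-f_0$, the choice of $\delta$ gives (c). Finally (d) follows from (2.5). ∎

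By (d) and Fatou's lemma, $\liminf\operatorname{tr}_{\omega_H}\omega_j<\infty$ almost everywhere. By (c), $\det\omega_j$ has a positive limit almost everywhere. Hence:

**(∗)** *At almost every $y\in U$, some subsequence of $\omega_j(y)$ converges to a positive definite form.*

This remains true after passing to any subsequence of $(\omega_j)$.

## 3. Proofs of Theorems A and B

### 3.1. A Bochner inequality

Let $\theta=\sum\theta_a\,dz_a$ be the Higgs field of a harmonic bundle. Its Chern curvature has components $-[\theta_a,\theta_b^*]$. In a unitary frame for $\omega_j$, put
$$M=\sum_a[\theta_a,\theta_a^*].$$
Let $s$ be a holomorphic section of $\mathcal F\otimes(\Omega^1_{U_j})^{\otimes m}$, where $\mathcal F$ is an associated bundle. Bochner's formula and Proposition 2.1(a) give
$$\Delta|s|^2\ge|\nabla s|^2+\langle Ms,s\rangle-m(1+e_j)|s|^2 .$$
Let $c>0$, and suppose that $h=\log(1+|s|^2/c)$ is integrable and that $\langle Ms,s\rangle\ge-C|s|^2$. Then
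$$\int\left(\frac{c\,|\nabla s|^2}{(c+|s|^2)^2}+\frac{\langle Ms,s\rangle-m|s|^2}{c+|s|^2}\right)\omega_j^n\le m\int e_j\omega_j^n.\tag{3.1}$$

To see this, note that $\big|\partial|s|^2\big|\le|s||\nabla s|$, so the integrand is at most $\Delta h+me_j$. It is also bounded below. Take cutoffs $\chi_k=\chi(w-k)$ increasing to 1. Their Laplacians are uniformly bounded and their supports of variation leave every compact set. So $\int\chi_k\Delta h\,\omega_j^n=\int h\Delta\chi_k\,\omega_j^n\to0$, which gives (3.1).

**Proposition 3.1.** *Let $\theta$ be the Higgs field of a VHS. Measure endomorphisms by a fixed positive multiple of the trace norm. Put*
$$\xi=i\sum\langle\theta_a,\theta_b\rangle\,dz_a\wedge d\bar z_b,$$
*and take the $\omega_j$ as in Proposition 2.1 for a set of forms containing $\xi$. Suppose that $\kappa>0$ and that $|M|^2\ge|\theta|^4/\kappa$ at every point, for every Hermitian metric on the tangent space. Then*
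$$\tfrac1{2\pi}\deg[\xi]\le\kappa v/n .$$
*If equality holds, then along a subsequence of the $\omega_j$ we have, almost everywhere,*
$$|\nabla\theta|\to0,\qquad|\theta|^2\to\kappa,\qquad|M|^2\to\kappa .$$

*Proof.* Apply (3.1) with $s=\theta$, $m=1$ and $c=\kappa$. Here $\langle[M,\theta],\theta\rangle=|M|^2$. With $x=|\theta|^2/\kappa$, the integrand equals
$$\frac{x-1}2+\frac{(x-1)^2}{2(1+x)}+\frac{|M|^2-|\theta|^4/\kappa}{\kappa(1+x)}+\frac{|\nabla\theta|^2}{\kappa(1+x)^2}.$$
The last three terms are non-negative. Since $\operatorname{tr}_{\omega_j}\xi=|\theta|^2$,
$$\int(x-1)\,\omega_j^n\longrightarrow(2\pi)^n\Big(\frac{n\deg[\xi]}{2\pi\kappa}-v\Big).$$
This gives the inequality.

In the equality case, the integrals of the last three terms tend to zero. By Proposition 2.1(c), these terms then tend to zero almost everywhere along a subsequence. ∎

**Lemma 3.2.** *If $|\nabla\theta|_{\omega_j}\to0$ almost everywhere, then the image of the lifted period map lies in a monodromy invariant Hermitian subdomain $X$, and has non-empty interior in $X$.*

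*Proof.* Let $U^\circ$ be the connected dense open set on which $\theta:T_U\to\operatorname{End}E$ has maximal rank, and let $B$ be its image there. The class of $\nabla\theta$ modulo $B$ is the second fundamental form of $B$. It does not depend on $j$, so it vanishes by (∗).

Thus $B$ is parallel. The curvature therefore preserves it, that is, $[[B,B^*],B]\subset B$. Also $[B,B]=0$. So
$$\mathfrak g_0=B\oplus[B,B^*]\oplus B^*$$
is a bundle of Lie algebras, preserved by the flat connection $\nabla+\theta+\theta^*$.

It is graded and stable under $*$. Hence it is reductive, and it is the complexification of a real Lie algebra preserving the polarization. A central element of degree $\pm1$ is normal and nilpotent, hence zero. The degree zero part consists of commutators. So $\mathfrak g_0$ is semisimple.

Let $G_0$ be the corresponding connected real group. It is closed and normalized by the monodromy. On the connected preimage of $U^\circ$ in $\tilde U$, the image of the differential of the period map is the tangent space to the $G_0$-orbit. So this preimage maps submersively to a single orbit $X$. As $X$ is closed, it contains the whole image. ∎

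**Proof of Theorem A.** We may assume $\kappa=\kappa(\mathbb V)>0$. Let $Z$ act on $E^p$ by $\bar p-p$. Then $[Z,\theta]=\theta$, $\operatorname{tr}Z=0$ and $|Z|^2=\kappa$. Hence
$$|\theta|^4=\operatorname{tr}(MZ)^2\le\kappa|M|^2 .$$
For the trace norm, $\xi$ is the curvature of $\bigotimes(\det E^p)^{p}$. So $\deg[\xi]=2\pi\sum p\deg E^p$. Now apply Proposition 3.1 and Lemma 3.2. ∎

### 3.2. Proof of Theorem B

By neatness the local monodromy is unipotent. By [De], $\mathbb W_{\mathbb C}$ is an orthogonal sum of irreducible VHS.

**(a) implies (b).** Use one sequence $\omega_j$ for all the summands. By Proposition 3.1, after passing to a subsequence, the full Higgs field satisfies $|\nabla\theta|_{\omega_j}\to0$ almost everywhere. Lemma 3.2 gives $X$, of dimension $n$, and a map $\psi:U\to S=\Gamma\backslash X$. The group $\Gamma$ acts freely on $X$.

Let $\omega_S$ be the pull-back of the invariant metric of $X$ with $\operatorname{Ric}=-\omega$. Let $e^{\varphi_S}$ be the density of $\omega_S^n$.

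The bundle $B=\psi^*T_S$ is a Hodge bundle of the sub-VHS $\mathfrak g_0\subset\operatorname{End}\mathbb W$, dual to its top Hodge bundle. Let $\bar B$ be its canonical extension and put $P=-c_1(\bar B)$. Then $P$ is nef and is represented by $\omega_S/2\pi$. The determinant of $\theta:T_Y(-\log D)\to\bar B$ gives
$$L=P+R,\qquad R\ge0 .$$

We claim that $P^n=v$. On $U^\circ$, the map $\theta$ identifies the Chern connection of $B$ with the Levi-Civita connection of $\omega_S$. So $\theta^{-1}\nabla\theta$ is the difference of the Levi-Civita connections of $\omega_S$ and $\omega_j$. Taking traces, and using (∗) and Proposition 2.1(c), we get $\partial\varphi=\partial\varphi_S$ almost everywhere.

Since $\varphi\in W^{1,1}_{\rm loc}$, it follows that $\nu=e^c\omega_S^n$ on $U^\circ$ for a constant $c$. In particular $i\partial\bar\partial\varphi=\omega_S$ there. The arithmetic–geometric mean inequality gives
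$$\omega_j\wedge\omega_S^{n-1}\ge e^{(\varphi_j-\varphi_S)/n}\omega_S^n .$$
Fatou's lemma and Proposition 2.1(d) now give $c\le0$. So
$$(2\pi)^nv=\int\nu\le\int\omega_S^n=(2\pi)^nP^n .$$
The reverse inequality holds because $R\ge0$. This proves the claim, and (2.1) gives $P^{n-1}\cdot R=0$.

Let $U^+\supset U$ be the complement of those components of $D$ that have non-trivial monodromy. By Griffiths [Gr, §9], the variation extends to $U^+$ and $\psi$ extends to a proper map $\psi^+:U^+\to S$. The support of $R$ contains $D\cap U^+$ and the critical locus of $\psi^+$.

If a component $R_0$ of $R$ met $U^+$ and had image of dimension $n-1$, then
$$(2\pi)^{n-1}P^{n-1}\cdot R_0=\int_{R_0\cap U^+}\omega_S^{n-1}>0,$$
which is impossible. So $\Sigma=\psi^+(R\cap U^+)$ is analytic of codimension at least two.

Over $S\setminus\Sigma$, the map $\psi^+$ is a finite connected covering whose source lies in $U$. The fundamental group of this source surjects onto $\pi_1(U)$, hence onto $\Gamma=\pi_1(S\setminus\Sigma)$. So the covering has degree one.

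**(b) implies arithmeticity.** Let $G'$ be the stabilizer of $X$ in the real automorphism group of the polarization. It is the product of the non-compact part of $G_0$ and a compact group normalizing it. So it has finite index in a real algebraic group. Since $\theta$ is Poincaré bounded, $S$ has finite volume, and $\Gamma$ is a lattice in $G'$.

The Zariski closure $\mathbf H$ of $\Gamma$ is defined over $\mathbb Q$, and $\mathbf H(\mathbb R)^0\subset G'$. By Borel's density theorem, $\mathbf H(\mathbb R)^0$ is transitive on $X$. The discrete group $\mathbf H(\mathbb Z)\cap G'$ contains the lattice $\Gamma$, so it contains it with finite index. Thus $S$ is arithmetic.

**(b) implies (a).** Let $(\bar S,D_S)$ be a smooth projective toroidal compactification. By [Mu], $K_{\bar S}+D_S$ is nef, and it is the extension of $K_S$ on which the invariant metric has logarithmic growth.

The map $\psi$ is algebraic by Borel's extension theorem. Blowing up inside $D$ changes neither side of (1.2), so we may assume that $\psi$ extends to a morphism $q:Y\to\bar S$. Then $P=q^*(K_{\bar S}+D_S)$, and $R=L-P$ is $q$-exceptional by (b). Hence $v=P^n$ and $\langle L^{n-1}\rangle=P^{n-1}$. So degrees of Hodge bundles are computed by integrating against $\omega_S^{n-1}$.

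Let $\mathbb V$ be an irreducible summand, with Higgs field $\theta$, and use the metric $\omega_S$ on $U^\circ$. There $\theta$ is parallel, so the mean curvature annihilates it. This says that $[M,\theta]=\theta$.

Thus $Z-M$ is self-adjoint, parallel, and commutes with $\theta$. It is therefore flat, hence scalar by irreducibility, hence zero because it is traceless. So $\operatorname{tr}_{\omega_S}\xi=\operatorname{tr}(MZ)=\kappa(\mathbb V)$. Integrating gives equality in (1.2). ∎

## 4. Commuting tuples in a Hermitian Lie algebra

Let $\mathfrak g=\mathfrak p^-\oplus\mathfrak k\oplus\mathfrak p^+$ be the complexified Lie algebra of $G$. Let $Z\in\mathfrak k$ act by $\pm1$ on $\mathfrak p^\pm$ and by $0$ on $\mathfrak k$. Let $x\mapsto x^*$ be minus the conjugation of the compact form.

Normalize the invariant form $(\ ,\ )$ so that long roots have square length 2, and put $\langle x,y\rangle=(x,y^*)$. On $\mathfrak p^+$ this is the metric $\omega_{\mathcal X}$. For an $n$-tuple $b=(b_i)$ put $M(b)=\sum[b_i,b_i^*]$, so that
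$$(M(b),\zeta)=\sum_i\langle[\zeta,b_i],b_i\rangle .$$

Call $\beta\in(\mathfrak p^+)^n$ and $\gamma\in(\mathfrak p^-)^n$ *compatible* if
$$[\beta_i,\gamma_j]=[\beta_j,\gamma_i]\quad\text{for all }i,j .$$
This says that the elements $\beta_i+\gamma_i$ commute. Put $\kappa_0=rn/(n+1)$.

### 4.1. The extremal tuples

By the polydisc theorem, each $x\in\mathfrak p^+$ is $K$-conjugate to $\sum_{k=1}^rt_kx_k$. Here $t_k\ge0$, and the $x_k$ are unit root vectors for strongly orthogonal long roots. Hence
$$|[x,x^*]|^2=2\sum t_k^4\ge\tfrac2r|x|^4,\tag{4.1}$$
with equality exactly when all $t_k$ are equal.

If all $t_k=1$, then $x$ is called a *maximal tripotent*. In that case $[[x,x^*],x]=2x$. By the restricted root theorem, the eigenvalues of $\operatorname{ad}[x,x^*]$ on $\mathfrak p^-$ then lie in $\{-1,-2\}$. In particular,
$$|[x,y]|^2=-\langle[[x,x^*],y],y\rangle\ge|y|^2\qquad(y\in\mathfrak p^-).\tag{4.2}$$

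**Lemma 4.1** (Royden's averaging argument). *Every non-zero $b\in(\mathfrak p^+)^n$ satisfies $|M(b)|^2\ge|b|^4/\kappa_0$. If equality holds, the $b_i$ are orthogonal and of equal length, and every vector in their span is a multiple of a maximal tripotent.*

*Proof.* Average (4.1) over $x=\sum c_ib_i$, where the $c_i$ are independent standard complex Gaussians. Since $[[b_i,b_j^*],b_k]$ is symmetric in $i$ and $k$, we get
$$2|M(b)|^2\ge\frac2r\Big(|b|^4+\sum_{i,j}|\langle b_i,b_j\rangle|^2\Big)\ge\frac2r\Big(1+\frac1n\Big)|b|^4 .$$
The equality statement follows from the equality cases of these two steps. ∎

**Lemma 4.2.** *Suppose that $n\ge2$ and that $b$ satisfies equality in Lemma 4.1. Then the only $\gamma$ compatible with $b$ is zero.*

*Proof.* Rescale so that the $b_i$ are maximal tripotents. Polarizing the identity $[[x,x^*],x]=\frac2r|x|^2x$ on their span gives
$$[[b_i,b_j^*],b_k]=\delta_{ij}b_k+\delta_{jk}b_i .$$
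Put $H_i=[b_i,b_i^*]$ and $a=[b_1,b_2^*]$. Then $H_1$ and $H_2$ commute, and $(a,\,H_1-H_2,\,a^*)$ is an $\mathfrak{sl}_2$-triple.

Decompose $\mathfrak p^-$ by the eigenvalues of $(H_1,H_2)$, which lie in $\{-1,-2\}^2$. The operator $\operatorname{ad}a$ maps the $(-2,-1)$-space isometrically to the $(-1,-2)$-space, and kills the other three spaces. Let $\gamma_2'$ be the $(-2,-1)$-component of $\gamma_2$, and let $\gamma_1'$ be the $(-1,-2)$-component of $\gamma_1$.

Put $T=[b_1,\gamma_2]=[b_2,\gamma_1]$. The identity in (4.2) gives $|T|^2\ge2|\gamma_2'|^2$ and $|T|^2\ge2|\gamma_1'|^2$. Also
$$|T|^2=\langle[b_1,\gamma_2],[b_2,\gamma_1]\rangle=-\langle[a,\gamma_2],\gamma_1\rangle\le|\gamma_2'||\gamma_1'|\le\tfrac12|T|^2 .$$
So $T=0$, and $\gamma_1=\gamma_2=0$ by (4.2). The same argument applies to any pair of indices. ∎

### 4.2. The optimal destabilizing element

Let $0\ne\beta\in(\mathfrak p^+)^n$. Consider the elements $\lambda=\lambda^*\in\mathfrak k$ for which every $\beta_i$ lies in the sum of the eigenspaces of $\operatorname{ad}\lambda$ with eigenvalue at least 1. The element $Z$ is one of them. Let $\lambda(\beta)$ be the one of least norm. It depends only on the span of the $\beta_i$.

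We use the following results of Kempf, Kirwan and Ness [Ke; Ki, §§6, 12; N], applied to the action of $K_{\mathbb C}$ on $(\mathfrak p^+)^n$.

- The elements $\lambda(\beta)$ are rational and lie in finitely many $K$-orbits.
- Let $\lambda=\lambda(\beta)$, and let $\beta^1$ be the component of $\beta$ of eigenvalue 1. The closure of the orbit of $\beta^1$ under the centralizer of $\lambda$ in $K_{\mathbb C}$ contains a tuple $b\ne0$ with
$$M(b)=\lambda,\qquad[\lambda,b_i]=b_i.\tag{4.3}$$

The tuple $b$ also lies in the closure of $K_{\mathbb C}\beta$, because the centre of $K_{\mathbb C}$ acts by all non-zero scalars. From (4.3) we get $|\lambda|^2=|b|^2$. Lemma 4.1 therefore gives
$$|\lambda(\beta)|^2\le\kappa_0,\tag{4.4}$$
with equality only if $b$ satisfies equality in Lemma 4.1.

**Lemma 4.3.** *If $\gamma$ is compatible with $\beta\neq0$, then every $\gamma_j$ lies in the sum of the eigenspaces of $\operatorname{ad}\lambda(\beta)$ with eigenvalue at least $-1$.*

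*Proof.* Suppose not. Let $-1-t$, with $t>0$, be the lowest eigenvalue occurring in $\gamma$. Taking lowest terms in the compatibility equations shows that the corresponding component of $\gamma$ is compatible with $\beta^1$.

The existence of a non-zero compatible tuple of eigenvalue $-1-t$ is a closed condition on $\beta^1$, invariant under the centralizer of $\lambda$. So there is a non-zero tuple of eigenvalue $-1-t$, again called $\gamma$, that is compatible with the tuple $b$ of (4.3).

Put $\sigma=Z-\lambda$. It commutes with all $b_i$ and $b_i^*$, and $[\sigma,\gamma_j]=t\gamma_j$.

**Step 1: two-step modules.** A *two-step module* is a Hermitian space $A=A^-\oplus A^+$ with operators $b_i:A^-\to A^+$, zero on $A^+$, such that $\lambda=\sum[b_i,b_i^*]$ acts by scalars $r_A-1$ on $A^-$ and $r_A$ on $A^+$.

*Claim. Let $A$ and $B$ be two-step modules with $r_A>r_B$. Suppose that $\gamma_j:A^+\to B^-$ satisfy $b_i\gamma_j=b_j\gamma_i$ and $\gamma_ib_j=\gamma_jb_i$. Then $\gamma=0$.*

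Fix $k,l$, and consider the graded map $\Phi=(\gamma_kb_l,\ b_l\gamma_k):A\to B$. It commutes with every $b_j$, since
$$b_j\gamma_kb_l=b_k\gamma_jb_l=b_k\gamma_lb_j=b_l\gamma_kb_j .$$
If $\Pi$ is the orthogonal projection onto a $b$-invariant subspace, then
$$\operatorname{tr}(\Pi\lambda)=\sum_i\big(|\Pi b_i|^2-|\Pi b_i\Pi|^2\big)\ge0 .$$
Let $p$ and $q$ be the ranks of $\Phi$ on $A^-$ and $A^+$. Apply this inequality to $\operatorname{im}\Phi$ and to $\ker\Phi$, and use $\operatorname{tr}_A\lambda=0$. We get
$$r_A(p+q)\le p\le r_B(p+q).$$
So $\Phi=0$ for all $k,l$. Therefore
$$(1+r_A-r_B)\gamma_k=\sum_l(\gamma_kb_lb_l^*+b_l^*b_l\gamma_k)=0,$$
which proves the Claim.

The lowest eigenvalue of $\lambda$ on $\operatorname{Hom}(A,B)$ is $-1-(r_A-r_B)$. So the Claim can be restated as follows: if the lowest eigenvalue in a tensor product of two two-step modules is less than $-1$, then its eigenspace contains no non-zero compatible tuple.

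**Step 2: classical $\mathfrak g$.** There is a faithful representation on which $Z$ has two eigenvalues. It is the standard representation for $\mathfrak{su}(p,q)$, $\mathfrak{sp}(2m,\mathbb R)$ and $\mathfrak{so}^*(2m)$, and the spin representation for $\mathfrak{so}(2,m)$.

The eigenspaces of $\sigma$ in it are two-step modules. The components of $\gamma$ map $A^+$ to $B^-$ for pairs of eigenspaces with $r_A-r_B=t$. The Claim gives $\gamma=0$, a contradiction.

**Step 3: $\mathfrak g$ of type $E_6$ or $E_7$.** The centralizer $\mathfrak h$ of $\sigma$ is a proper Levi subalgebra, so its simple ideals $\mathfrak h_l$ have rank at most 6. By (4.3), $b$ and $\lambda$ lie in $\bigoplus\mathfrak h_l$, and their components $b^{(l)}$ and $\lambda_l$ again satisfy (4.3). On $\mathfrak h_l$ we have $\operatorname{ad}\lambda_l=\operatorname{ad}Z$, so $\lambda_l$ is zero or a minuscule coweight.

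After projecting, we may assume that $\gamma$ lies in an irreducible $\mathfrak h$-submodule $R\subset\mathfrak g$ on which $\sigma=t$. Write $R=R^{-1}\oplus R^0\oplus R^1$ for the grading by $Z$. Then $\lambda=k-t$ on $R^k$. Since $\lambda$ is traceless on $R$,
$$\dim R^1-\dim R^{-1}=t\dim R>0.\tag{4.5}$$

Write $R=\bigotimes R_l$. Since $\mathfrak g$ is simply laced, each $R_l$ is trivial or minuscule. Define the *width* of $R_l$ to be the difference between the extreme eigenvalues of $\lambda_l$ on it. The widths are integers with sum 2. If a width is zero, then $\lambda_l$ and $b^{(l)}$ act as zero on that factor.

If two factors have width one, Step 1 gives a contradiction. Otherwise we may replace $R$ by a single factor $R_1$ of width two, and $b$ by $b^{(1)}$. By (4.5), $R$ is not self-dual. The list of minuscule representations leaves two cases.

*(i) $\mathfrak h_1$ has type $D_5$ or $E_6$.* Width two and (4.5) force the graded dimensions of $R$ to be $(1,10,5)$ or $(1,16,10)$.

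After a unitary change of basis of $\mathbb C^n$, we have $\gamma_1\ne0$ and $\gamma_j=0$ for $j\ge2$. So $b_j\gamma_1=0$ for $j\ge2$. The annihilator of the line $R^{-1}$ in $\mathfrak p^+\cap\mathfrak h_1$ is a proper submodule of an irreducible $(\mathfrak k\cap\mathfrak h_1)$-module, so it is zero.

Thus $b_j=0$ for $j\ge2$, and $b_1,\lambda_1,b_1^*$ span a copy of $\mathfrak{sl}_2$. The spectrum of $\lambda_1$ on $R$ is then symmetric, which contradicts $t>0$.

*(ii) $\mathfrak h_1=\mathfrak{sl}(A)$ and $R=\Lambda^kA$, where $A$ is a two-step module of dimension $d\le7$.* The width is $\min(k,\,d-k,\,\dim A^-,\,\dim A^+)$.

If $k=2$ or $k=d-2$, then $R$ lies in $A\otimes A$ or in $A^*\otimes A^*$, and Step 1 applies. Otherwise $d=7$, because $R$ is not self-dual. Replacing $A$ by $A^*$ if necessary, we have $\dim A^-=2$ and $\dim A^+=5$. Then (4.5) forces $k=3$, with graded dimensions $(5,20,10)$.

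Identify $R^{-1}=\Lambda^2A^-\otimes A^+$ with $A^+$. Compatibility becomes
$$b_iu\wedge\gamma_j=b_ju\wedge\gamma_i\qquad(u\in A^-).$$
The vectors $b_iu$ span $A^+$, since $\sum b_ib_i^*=2/7$ there. Choose the basis of $\mathbb C^n$ so that $\gamma_1,\dots,\gamma_m$ are independent and the other $\gamma_j$ vanish.

- If $m=1$, then $b_ju\in\mathbb C\gamma_1$ for $j\ge2$. So the span has dimension at most 3.
- If $m\ge2$, then $b_iu=0$ for $i>m$, and $b_iu\in\mathbb C\gamma_i+\mathbb C\gamma_j$ for distinct $i,j\le m$. For $m=2$ the span has dimension at most 2.
- If $m\ge3$, it follows that $b_iu=c_i\gamma_i$ with $c_i=-c_j$ for all distinct $i,j\le m$. So the span is zero.

Each case contradicts $\dim A^+=5$. ∎

The last lemma is Mumford's shifting argument [N, Appendix].

**Lemma 4.4.** *Let $\lambda=\lambda(\beta)$. There are positive integers $N$ and $m=N|\lambda|^2$, an irreducible $K_{\mathbb C}$-module $V$ with extremal weight $N\lambda$, and an equivariant linear map $\Pi:(\mathfrak p^+)^{\otimes m}\to V$ such that $\Pi\circ\beta^{\otimes m}\ne0$. Here $\beta$ is regarded as a linear map $\mathbb C^n\to\mathfrak p^+$.*

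*Proof.* Choose $N$ such that $N\lambda$ is a weight and $m$ is an integer. Let $y\in V^*$ be a non-zero vector of weight $-N\lambda$. By (4.3), the normalized moment map of $b^{\otimes m}\otimes y$ is
$$m\lambda/|\lambda|^2-N\lambda=0 .$$
By the Kempf–Ness theorem its orbit is closed. So some invariant linear form is non-zero on its $k$-th tensor power, for some $k\geq1$.

The vector $y^{\otimes k}$ generates the irreducible module of extremal weight $-kN\lambda$. After replacing $(N,m)$ by $(kN,km)$, a component of the invariant form gives a map $\Pi$ with $\Pi\circ b^{\otimes m}\ne0$. Since $b\in\overline{K_{\mathbb C}\beta}$, also $\Pi\circ\beta^{\otimes m}\ne0$. ∎

## 5. Proofs of Theorem C and its corollaries

### 5.1. Proof of Theorem C

The map $f$ defines a holomorphic principal $K_{\mathbb C}$-bundle with a holomorphic Higgs field $\theta=\beta+\gamma$. The components $\beta$ and $\gamma$ take values in the bundles associated with $\mathfrak p^+$ and $\mathfrak p^-$. They are compatible at every point, because $\theta\wedge\theta=0$. Moreover
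$$\operatorname{tr}_{\omega}f^*\omega_{\mathcal X}=|\beta|^2-|\gamma|^2 .$$

Reversing the complex structure of $\mathcal X$ changes the sign of $\tau$. So it suffices to bound $\tau$ from above, and we may assume $\beta\not\equiv0$. Take the $\omega_j$ of Proposition 2.1 for the form $f^*\omega_{\mathcal X}$.

Where $\beta(y)\ne0$, put $\lambda_y=\lambda(\beta(y))$. Choose a point at which $|\lambda_y|$ is largest, and call this element $\lambda$. Lemma 4.4 gives a holomorphic section
$$s=\Pi\circ\beta^{\otimes m}\not\equiv0$$
of $\mathcal V\otimes(\Omega^1_U)^{\otimes m}$, where $\mathcal V$ is the bundle associated with $V$.

Let $y$ be any point with $s(y)\ne0$. All eigenvalues of $\lambda_y$ occurring in $s(y)$ are at least $m=N|\lambda|^2$. On the other hand, every weight of $V$ has norm at most $N|\lambda|$, and $|\lambda_y|\le|\lambda|$. By Cauchy–Schwarz, $|\lambda_y|=|\lambda|$, and $s(y)$ has pure weight $N\lambda_y$ for a Cartan subalgebra containing $\lambda_y$. Hence
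$$\frac{\langle Ms,s\rangle}{N|s|^2}=(M,\lambda_y)=\langle[\lambda_y,\beta],\beta\rangle+\langle[\lambda_y,\gamma],\gamma\rangle\ge|\beta|^2-|\gamma|^2 .$$
The last step uses the definition of $\lambda_y$ and Lemma 4.3.

By tameness, the right side is bounded on $U_j$, and $\log(1+|s|^2/c)=O(1+w)$ is integrable. So (3.1) applies. Drop its first term and let $c\to0$:
$$\int\big(\operatorname{tr}_{\omega_j}f^*\omega_{\mathcal X}-|\lambda|^2\big)\,\omega_j^n\le|\lambda|^2\int e_j\omega_j^n .$$
Letting $j\to\infty$ and using (4.4), we obtain
$$\tau(f)\le|\lambda|^2\,\frac vn\le r\,\frac v{n+1}.$$

Now suppose that equality holds and $n\ge2$. Then $|\lambda_y|^2=\kappa_0$ wherever $s(y)\ne0$. At such a point, the closure of $K_{\mathbb C}\beta(y)$ contains a tuple satisfying equality in Lemma 4.1. Admitting a non-zero compatible tuple is a closed and $K_{\mathbb C}$-invariant condition. So Lemma 4.2 gives $\gamma(y)=0$. These points are dense, so $f$ is holomorphic.

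The adjoint bundle is therefore a VHS with Higgs field $\beta$. By Lemma 4.1, Proposition 3.1 applies with $\kappa=\kappa_0$, and we are in its equality case. By Lemma 3.2, $f$ maps to a totally geodesic Hermitian subdomain $X\subset\mathcal X$, with non-empty interior.

By (∗) and Proposition 3.1, at almost every $y$ there is a metric on $T_yU$ for which $|\beta|^2=|M|^2=\kappa_0$. By Lemma 4.1, $df$ has rank $n$ there, and every tangent vector of $X$ satisfies equality in (4.1). So $X$ is a maximal ball. ∎

We record a consequence of (4.2), obtained by writing a real tangent vector as $y+y^*$ with $y\in\mathfrak p^-$.

**(†)** *No non-zero real tangent vector of $\mathcal X$ commutes with the tangent space of a maximal ball.*

### 5.2. Reduction to reductive representations

In both corollaries the Toledo invariant depends only on the characteristic class $\rho^*[\omega_{\mathcal X}]\in H^2(U,\mathbb R)$. For lattices this is shown in §5.4. So it is constant in continuous families.

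A non-reductive $\rho$ degenerates, under conjugation, to a reductive $\rho'$ with image in a Levi subgroup of a proper parabolic subgroup. Theorem C applied to $\rho'$ gives the inequality for $\rho$.

We may choose the map for $\rho'$ with values in the symmetric space of this Levi subgroup. Its split centre gives a non-zero tangent vector commuting with the image of the differential. By Theorem C and (†), equality is then impossible. So equality forces $\rho$ to be reductive.

### 5.3. Proof of Corollary D

Only the equality case remains. After blowing up, there is a morphism $q:Y\to Y_c$, and degrees are computed with $q^*K_{Y_c}$ by (2.1). By [T], $q$ induces an isomorphism of fundamental groups.

Suppose that $\tau(\rho)=rv/(n+1)$, and let $f:\tilde Y\to\mathbb B^n$ be the holomorphic map given by Theorem C. The fibres of $\tilde Y\to\tilde Y_c$ are compact and connected. So $f$ descends to $f_c:\tilde Y_c\to\mathbb B^n$.

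The bundle $f_c^*K_{\mathbb B^n}$ descends to a line bundle $P$ on $Y_c$. The Jacobian gives $K_{Y_c}=P+R$ with $R$ effective. The equality for $\tau$ says that $P\cdot K_{Y_c}^{n-1}=K_{Y_c}^n$. Since $K_{Y_c}$ is ample, $R=0$ and $P$ is ample.

The points that are not isolated in their $f_c$-fibre form an invariant analytic set, which descends to $Y_c$. On each component $W$ of it, $f_c$ has generic rank less than $\dim W$. This would give $P^{\dim W}\cdot W=0$, so the set is empty.

Thus $f_c$ has discrete fibres and is unramified in codimension one. By purity of the branch locus it is a local biholomorphism. In particular $Y_c$ is smooth. The pulled-back metric is complete because $Y_c$ is compact. So $f_c$ is a covering of $\mathbb B^n$, hence an isomorphism.

The converse follows from the identity $\omega_{\mathcal X}=\frac r{n+1}\omega_{\mathbb B}$ on a maximal ball. ∎

### 5.4. Proof of Corollary E

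Choose a neat normal subgroup $\Gamma_0\subset\Gamma$ of finite index. Put $U=\Gamma_0\backslash\mathbb B^n$ and $\omega=\omega_{\mathbb B}$. Then $U$ has a smooth projective toroidal compactification $(Y,D)$ with $L$ nef and big [Mu, Mk].

Burger and Iozzi represent $\rho^*[\omega_{\mathcal X}]$ by a bounded closed form $\xi$ on $U$. In our normalization, $\rho$ is maximal when
$$\Big|\int\xi\wedge\omega^{n-1}\Big|=\frac r{n+1}\int\omega^n.\tag{5.1}$$

We first compare this with $\tau$. In a cusp with Siegel coordinates $(z_0,z')$, put $t=\operatorname{Im}z_0-|z'|^2$. Then $\omega=-(n+1)\,i\partial\bar\partial\log t$, and $d\log t$ is bounded. The form $dz_0\wedge dz'$ generates $L$ near the boundary, and its square norm is a constant times $t^{n+1}$.

Let $\chi$ be a cutoff supported in the cusps and equal to 1 deep inside them. Put
$$\omega_c=\omega+(n+1)\,i\partial\bar\partial(\chi\log t).$$
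This form has compact support in $U$. It is the curvature of a smooth metric on $L$, and it differs from $\omega$ by the differential of a bounded form. By Stokes' theorem,
$$\int\omega^n=(2\pi)^nv,\qquad\int\xi\wedge\omega^{n-1}=\int\xi\wedge\omega_c^{n-1}.$$
Since $n\ge2$, the last integral depends only on the class of $\xi$ in $H^2(U,\mathbb R)$. For a tame equivariant map $f$ it therefore equals $(2\pi)^n\tau(f)$.

By §5.2 and Theorem C, there is a $\Gamma_0$-equivariant map $f$ from $\mathbb B^n$ to a maximal ball. After reversing the complex structure of $\mathcal X$ if necessary, $f$ is holomorphic. The Schwarz–Pick lemma gives $f^*\omega_{\mathcal X}\le\frac r{n+1}\omega$. By (5.1) equality holds everywhere. So $f$ is an isomorphism onto the maximal ball.

We now show that $f$ is $\Gamma$-equivariant. For $g\in\Gamma$, the map $f'=\rho(g)^{-1}\circ f\circ g$ is also totally geodesic and $\Gamma_0$-equivariant. The function $d(f,f')$ is convex and $\Gamma_0$-invariant. By recurrence of the geodesic flow it is constant. If it were positive, the flat strip theorem would give a non-zero vector commuting with the tangent space of the ball, contradicting (†). So $f'=f$.

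The totally geodesic embedding $f$ is induced by a homomorphism $\iota:SU(n,1)\to G$, whose image is generated by products of geodesic symmetries at points of the ball. Each $c(g)=\iota(g)^{-1}\rho(g)$ fixes the ball pointwise. The pointwise stabilizer of the ball is compact and commutes with these symmetries. Hence $c$ is a homomorphism with the stated properties. ∎
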